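\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{precise}{Theorem~\ref{thm:main}, quantitative form}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}

\title{Erd\H{o}s's problem on independent $k$-sets in triangle-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f(n,k)$ be the least number of independent sets of size $k$ in a triangle-free graph on $n$ vertices. The problem of determining $f(n,k)$ goes back to Erd\H{o}s (1962). His conjectured answer was refuted by Nikiforov (2001), and the problem has been solved only for a few small values of $k$.

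We solve it asymptotically in $k$, by proving that $f(n,k)=\bigl((2+o(1))\frac{\log k}{k}\bigr)^k\binom nk$ as $k\to\infty$, uniformly for $n\ge k^3$. The lower bound adapts the counting version of Shearer's induction due to Buys, van den Heuvel and Kang (2025). The upper bound comes from counting independent sets in a product form of the construction of Hefty, Horn, King and Pfender (2025). We deduce the same asymptotics for the Ramsey multiplicity of a triangle versus $K_k$, and show that balanced blow-ups of Ramsey graphs are not asymptotically optimal.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\noindent
For a graph $G$, let $i_k(G)$ be the number of \emph{independent $k$-sets} of $G$, that is, sets of $k$ vertices no two of which are adjacent. We write $N(v)$ for the neighbourhood of a vertex $v$, and put $N[v]=N(v)\cup\{v\}$ and $\deg(v)=|N(v)|$. The average degree of $G$ is $d(G)$ and its independence number is $\alpha(G)$. A \emph{blow-up} of $G$ replaces each vertex by an independent set and each edge by a complete bipartite graph; it is \emph{balanced} if these sets have equal size. Logarithms are natural.

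This paper is about a question of Erd\H{o}s~\cite{Erd62} from 1962.
\begin{quote}
\emph{How few independent $k$-sets can a triangle-free graph on $n$ vertices have?}
\end{quote}
Denote the minimum by $f(n,k)$, and let $c_k=\lim_{n\to\infty}f(n,k)/\binom nk$. Since $f(n,k)>0$ exactly when $n\ge R(3,k)$, this is the counting version of the problem of determining the Ramsey number $R(3,k)$. We answer it up to a factor $e^{o(k)}$.

Erd\H{o}s posed the question for an arbitrary forbidden clique, and conjectured that Tur\'an graphs are optimal. For triangles this would give $c_k=2^{1-k}$, which is correct for $k=3$ by Goodman's theorem~\cite{Goo59}. Nikiforov~\cite{Nik01} disproved the conjecture for $k\ge4$, using blow-ups of the pentagon. With flag algebras, Das, Huang, Ma, Naves and Sudakov~\cite{DHMNS13} and Pikhurko and Vaughan~\cite{PV13} settled the next few cases: blow-ups of the pentagon are optimal for $k\in\{4,5\}$, and blow-ups of the Clebsch graph for $k\in\{6,7\}$. Such computations are feasible only for small $k$. The behaviour for large $k$ was left open in~\cite{DHMNS13}, together with the question of whether blow-ups of Ramsey graphs are optimal.

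For large $k$, the bounds we know of come from estimates for $R(3,k)$. Its order is $k^2/\log k$, by Ajtai, Koml\'os and Szemer\'edi~\cite{AKS80} and Kim~\cite{Kim95}, and the results of Hefty, Horn, King and Pfender~\cite{HHKP25} and Shearer~\cite{She83} give
\[\bigl(\tfrac12+o(1)\bigr)\frac{k^2}{\log k}\le R(3,k)\le(1+o(1))\frac{k^2}{\log k}.\]
Averaging over sets of $R(3,k)$ vertices in one direction, and blowing up a Ramsey graph with independence number about $k/\log k$ in the other, one obtains
\[\Bigl(\frac1e+o(1)\Bigr)\frac{\log k}{k}\le c_k^{1/k}\le O\Bigl(\frac{(\log k)^2}{k}\Bigr).\]
Although the leading constant of $R(3,k)$ is unknown, that of $c_k^{1/k}$ can be determined.

\begin{theorem}\label{thm:main}
As $k\to\infty$, we have $f(n,k)=\Bigl((2+o(1))\dfrac{\log k}{k}\Bigr)^k\dbinom nk$ uniformly for $n\ge k^3$. In particular, $c_k^{1/k}=(2+o(1))\dfrac{\log k}{k}$.
\end{theorem}

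\noindent
The constant comes from balancing two sources of independent sets in a triangle-free graph of edge density $p$. A largest neighbourhood contains at least about $p^k\binom nk$ of them. We prove that there are also at least about $e^{-pk^2/2}\binom nk$ of them, as in a random graph of the same density. The two quantities agree when $p\approx2(\log k)/k$, and we exhibit a graph of this density that attains them. The proofs give the following error terms.

\begin{precise}
There is a constant $C$ such that, for all sufficiently large $k$ and all $n\ge k^3$,
\[\frac{2\log k-4\log\log k}{k}\le\Bigl(f(n,k)\Big/\binom nk\Bigr)^{1/k}\le\frac{2\log k+C(\log\log k)^2}{k}.\]
\end{precise}

We also obtain information on the graphs that come close to the minimum.

\begin{corollary}\label{cor:structure}
Let $k\to\infty$, and let $G=G_k$ be triangle-free graphs on $n\ge k^3$ vertices with $i_k(G)\le\bigl((2+o(1))\frac{\log k}{k}\bigr)^k\binom nk$.
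\begin{enumerate}[\rm(i)]
\item Both $d(G)$ and $\alpha(G)$ equal $(2+o(1))\frac{\log k}{k}n$.
\item If $G$ is a balanced blow-up of a graph $H$ on $h$ vertices, then $h\ge k^{3-o(1)}$ and $\alpha(H)\ge h^{2/3-o(1)}$.
\end{enumerate}
\end{corollary}

\noindent
An extremal graph for a Ramsey number $R(3,\ell)$ has independence number $O(\sqrt{h\log h})$ when it has $h$ vertices. So, however $\ell$ is chosen, its balanced blow-ups are not optimal for large $k$.

The \emph{Ramsey multiplicity} $m_k$ of a triangle versus $K_k$ is the limit, as $n\to\infty$, of the minimum over all $n$-vertex graphs of the proportion of triples that are triangles plus the proportion of $k$-sets that are independent. Small cases were studied by Parczyk, Pokutta, Spiegel and Szab\'o~\cite{PPSS22}.

\begin{corollary}\label{cor:multiplicity}
We have $m_k^{1/k}=(2+o(1))\dfrac{\log k}{k}$ as $k\to\infty$.
\end{corollary}

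Lower bounds on the total number of independent sets in triangle-free graphs were proved in~\cite{CM14,CDM14,DJPR18}. Buys, van den Heuvel and Kang~\cite{BHK25} obtained a sharp one in terms of the average degree by turning Shearer's induction into a counting argument. They expand the independence polynomial at a uniformly random vertex and apply Jensen's inequality, after which only the expected numbers of deleted vertices and edges matter. Our lower bound rests on this idea. Their theorem does not isolate a single coefficient of the polynomial, so we run the induction on $k$ instead, with a power of a linear function of $n^2$, $n$ and the number of edges as the potential. A linear potential of a similar kind was used for diagonal Ramsey numbers in~\cite{GNNW24}.

The graph in our upper bound overlays blow-ups of two random graphs. This construction is due to Hefty, Horn, King and Pfender~\cite{HHKP25}, following ideas in~\cite{AR05,CJMS25}; see also~\cite{HHHKP26}. For $R(3,k)$ one uses it on about $k^2/\log k$ vertices and shows that no independent $k$-set remains. We use it on about $k^4$ vertices, where there are many, and our contribution is to count them.

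\subsection*{Sampling with replacement}
For a graph $G$ with at least one vertex, let $t_k(G)$ be the probability that $k$ vertices, chosen uniformly and independently, span no edge. A vertex may be chosen more than once. This parameter lets one graph serve for all $n$.

\begin{lemma}\label{lem:sampling}
If $G$ is triangle-free, then $f(n,k)\le t_k(G)\binom nk$ for all $n\ge k$. Moreover, $c_k$ is the infimum of $t_k(G)$ over all triangle-free $G$.
\end{lemma}

\begin{proof}
Choose vertices $v_1,\dots,v_n$ of $G$ uniformly and independently, and join $i,j\in\{1,\dots,n\}$ if $v_iv_j$ is an edge. The resulting graph is triangle-free, and its expected number of independent $k$-sets is $t_k(G)\binom nk$. Conversely, any $n$-vertex graph satisfies $t_k(G)\le i_k(G)/\binom nk+k^2/n$.
\end{proof}

\section{Proof of the lower bound}\label{sec:proof}

\noindent
We bound $i_k(G)$ for every $k$ and every average degree, in Theorem~\ref{thm:count} below. An induction reduces the task to a linear recurrence, which we then solve. Write $x_+=\max\{x,0\}$.

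\begin{lemma}\label{lem:induction}
Let $0<q<1/2$, and let $a_2,a_3,\dots$ be real numbers with $a_2\ge q$ and
\begin{equation}\label{eq:recurrence}
(1-2q)a_{k+1}\ge(1-q)a_k+2q\qquad\text{for all $k\ge2$}.
\end{equation}
For a graph $G$ with $n$ vertices and $m$ edges, put $\Phi_k(G)=qn^2-2m-a_kn$. If $G$ is triangle-free and $k\ge2$, then
\[k!\,i_k(G)\ge(1-2q)^{k(k-1)/4}\bigl(\Phi_k(G)/q\bigr)_+^{k/2}.\]
\end{lemma}

\begin{proof}
The numbers $a_k$ are positive and increasing. For $k=2$ the claim holds because $2i_2(G)=n^2-2m-n\ge\Phi_2(G)/q$.

Suppose that it holds for some $k\ge2$, and consider $k+1$. We may assume that $\Phi_{k+1}(G)>0$. Then $n\ge1$, and $d=2m/n$ satisfies $d<qn$. Let $\mathbf v$ be a uniformly random vertex, and let $G'=G-N[\mathbf v]$ have $n'$ vertices and $m'$ edges. Counting ordered independent sets by their first vertex gives
\begin{equation}\label{eq:expand}
(k+1)!\,i_{k+1}(G)=n\,\E\bigl[k!\,i_k(G')\bigr].
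\end{equation}
We have $\E[n']=n-1-d$, and hence $\E[(n')^2]\ge n^2-2n(d+1)$. As $G$ is triangle-free, no edge lies inside $N(\mathbf v)$, so
\[\E[m-m']=\E\Bigl[\sum_{u\in N(\mathbf v)}\deg(u)\Bigr]=\frac1n\sum_u\deg(u)^2\ge d^2.\]
Therefore
\begin{align*}
\E[\Phi_k(G')]&\ge qn^2-2qn(d+1)-dn+2d^2-a_k(n-d)\\
&=\Bigl(1-\frac{2d}{n}\Bigr)\Phi_{k+1}(G)+(a_{k+1}-a_k-2q)n-(2a_{k+1}-a_k)d\\
&\ge(1-2q)\Phi_{k+1}(G)+\bigl((1-2q)a_{k+1}-(1-q)a_k-2q\bigr)n,
\end{align*}
where the last step uses $d<qn$. The final term is non-negative by~\eqref{eq:recurrence}. The function $x\mapsto x_+^{k/2}$ is convex and non-decreasing, so~\eqref{eq:expand}, the induction hypothesis and Jensen's inequality yield
\[(k+1)!\,i_{k+1}(G)\ge n\,(1-2q)^{k(k-1)/4+k/2}\bigl(\Phi_{k+1}(G)/q\bigr)^{k/2}.\]
Since $n\ge(\Phi_{k+1}(G)/q)^{1/2}$, the claim for $k+1$ follows.
\end{proof}

\noindent
The sequence $a_k=2\bigl(\frac{1-q}{1-2q}\bigr)^k-2$ satisfies~\eqref{eq:recurrence} with equality. It has $a_2\ge q$ and $a_k\le2e^{qk/(1-2q)}$, so we have proved the following.

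\begin{theorem}\label{thm:count}
Let $G$ be a triangle-free graph on $n\ge1$ vertices with average degree $d$. For all $k\ge2$ and $0<q<1/2$,
\[k!\,i_k(G)\ge n^k(1-2q)^{k(k-1)/4}\Bigl(1-\frac{d+2e^{qk/(1-2q)}}{qn}\Bigr)_+^{k/2}.\]
\end{theorem}

From now on $k$ is large and $L=\log k$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Let $G$ be triangle-free, with $n\ge k^3$ vertices and average degree $d$, and put $p=(2L-4\log L)/k$. It suffices to show that $k!\,i_k(G)\ge(pn)^k$.

If $d\ge pn+k$, then this follows by counting ordered $k$-sets in a largest neighbourhood. Suppose that $d<pn+k$, and take $q=p+3/k$. Then $2e^{qk/(1-2q)}=O(k^2/L^4)$, while $n/k\ge k^2$, so
\[1-\frac{d+2e^{qk/(1-2q)}}{qn}\ge\frac1{qk}\ge\frac1{2L}.\]
Also $(1-2q)^{(k-1)/4}=e^{-qk/2+o(1)}=\Omega(L^2/k)$. Theorem~\ref{thm:count} now gives
\begin{equation}\label{eq:sparse}
\bigl(k!\,i_k(G)\bigr)^{1/k}=\Omega\bigl(nL^{3/2}/k\bigr),
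\end{equation}
which is larger than $pn$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:structure}]
The hypothesis rules out~\eqref{eq:sparse}, so $d(G)\ge(2-o(1))Ln/k$. On the other hand, $d(G)\le\alpha(G)$ and $(\alpha(G)-k)^k\le k!\,i_k(G)$. This proves~(i).

For~(ii), note that $d(H)/h=d(G)/n$ and $\alpha(H)/h=\alpha(G)/n$, so both are $(2+o(1))L/k$. In particular, the bound on $\alpha(H)$ will follow from the bound on $h$. All degrees in $H$ are at most $\alpha(H)$, so $h\le\alpha(H)(\alpha(H)+1)$, and hence $h\ge k^{2-o(1)}$. If the bound on $h$ fails, then along a subsequence we have $h=k^{\beta+o(1)}$ with $2\le\beta<3$.

Fix $0<x<(\beta-1)/2$, and put $j=\lfloor xk\rfloor$ and $q=d(H)/h+2/k$. Then $2e^{qj/(1-2q)}=k^{2x+o(1)}\le h/k$, so Theorem~\ref{thm:count} gives $j!\,i_j(H)\ge h^jk^{-(x^2+o(1))k}$. Given an ordered independent $j$-set of $H$, choose a vertex of $G$ from each of its $j$ classes, and then $k-j$ further vertices from the union of these classes. Since $n/h\to\infty$, this shows that
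\[k!\,i_k(G)\ge j!\,i_j(H)\Bigl(\frac nh\Bigr)^j\Bigl(\frac{jn}{2h}\Bigr)^{k-j}\ge n^kk^{-(x^2+(\beta-1)(1-x)+o(1))k}.\]
The hypothesis therefore forces $x^2+(\beta-1)(1-x)\ge1$. But as $x\to(\beta-1)/2$ the left-hand side tends to $1-(3-\beta)^2/4<1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multiplicity}, given Theorem~\ref{thm:main}]
Clearly $m_k\le c_k$. Consider a graph on at least $k^3$ vertices in which the proportion of triples that are triangles is at most $k^{-9}$. A random set of $k^3$ of its vertices is triangle-free with probability at least $5/6$. Averaging over such sets gives
\[m_k\ge\min\Bigl\{k^{-9},\ \tfrac56f(k^3,k)\Big/\binom{k^3}{k}\Bigr\}.\qedhere\]
\end{proof}

When vertices may be repeated, the same induction gives the random-graph bound with no error term.

\begin{proposition}\label{prop:exact}
If $G$ is a triangle-free graph on $n$ vertices with average degree $pn$, then $t_k(G)\ge(1-p)^{\binom k2}$ for all $k\ge2$.
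\end{proposition}

\begin{proof}
There is equality for $k=2$. For the step from $k$ to $k+1$, let $\mathbf v$ be a uniformly random vertex, and let $G'=G-N(\mathbf v)$ have $n'\ge1$ vertices and $m'$ edges. Put $X=(n')^2$ and $Y=X-2m'$. By the induction hypothesis,
\[n^kt_{k+1}(G)=\E\bigl[(n')^kt_k(G')\bigr]\ge\E\Bigl[\bigl(X(Y/X)^{k-1}\bigr)^{k/2}\Bigr].\]
With $\mu=\E[\deg(\mathbf v)^2]/n^2\ge p^2$, we have $\E X=(1-2p+\mu)n^2$ and, as $G$ is triangle-free, $\E Y=(1-3p+3\mu)n^2$. Hence $\E X\ge(1-p)^2n^2$ and $\E Y\ge(1-p)\E X$. The function $x(y/x)^{k-1}$ is jointly convex for $x,y>0$, and so is its $(k/2)$th power. By Jensen's inequality, the right-hand side above is at least $\bigl(n^2(1-p)^{k+1}\bigr)^{k/2}$.
\end{proof}

\begin{remark}\label{rem:allk}
We also have $t_k(G)\ge p^k$, from a largest neighbourhood. By Lemma~\ref{lem:sampling}, it follows for every $k\ge2$ that $c_k^{1/k}$ is at least the root in $(0,1)$ of $p=(1-p)^{(k-1)/2}$. This root is $(2\log k-2\log\log k+O(1))/k$.
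\end{remark}

\section{Sharpness}\label{sec:sharpness}

\noindent
The case $\gamma=1$ of the next proposition, with Lemma~\ref{lem:sampling}, gives the upper bound in both forms of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:construction}
Fix $\gamma\in(0,1]$, and put $L=\log k$, $\rho=\gamma L/k$ and $\rho'=(1+L^{-2})\rho$. For large $k$ there is a triangle-free graph $G$ with maximum degree at most $2\rho'|V(G)|$ such that
\[t_k(G)^{1/k}\le\bigl(2\rho+k^{-\gamma}\bigr)\Bigl(1+O\Bigl(\frac{(\log L)^2}{L}\Bigr)\Bigr).\]
\end{proposition}

\noindent
Implicit constants in this section may depend on $\gamma$. Set
\[h=\lfloor k^2/L^{12}\rfloor,\qquad\tau=L^{-10},\qquad s=\lceil L^{12}\rceil,\]
so that $h\rho^2\le\tau$ and $\tau s\ge L^2$. Write $[h]=\{1,\dots,h\}$. Given graphs $H_1,H_2$ on $[h]$, define a graph $H_1*H_2$ on $[h]^2$ by joining $(x^1,x^2)$ to $(y^1,y^2)$ if
\begin{enumerate}[(a)]
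\item $x^\sigma y^\sigma$ is an edge of $H_\sigma$ for at least one $\sigma\in\{1,2\}$, and
\item for each $\sigma\in\{1,2\}$, no vertex of $H_\sigma$ is adjacent to both $x^\sigma$ and $y^\sigma$.
\end{enumerate}
This graph is triangle-free: two sides of a triangle would satisfy~(a) with the same $\sigma$, and then the third side would violate~(b).

We take $H_1,H_2$ to be independent binomial random graphs $G(h,\rho)$. We need to control the pairs lost to~(b). As in~\cite{HHKP25}, we separate out the few vertices that have many neighbours among the sampled points.

Call a graph $H$ on $[h]$ \emph{typical} if its maximum degree is at most $\rho'h$ and every set $S$ of at most $s$ vertices satisfies
\begin{equation}\label{eq:typical}
|\{v:d_S(v)\ge2\}|\le9\tau s^2\qquad\text{and}\qquad\sum_{v:\,d_S(v)\ge3}d_S(v)\le20s,
\end{equation}
where $d_S(v)=|N(v)\cap S|$. In particular, two distinct vertices of a typical graph have at most $s^2$ common neighbours.

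\begin{lemma}\label{lem:typical}
The random graph $G(h,\rho)$ is typical with probability $1-o(1)$.
\end{lemma}

\begin{proof}
The degree bound follows from Chernoff's inequality, as $\rho h=k^{1-o(1)}$.

For a fixed $S$, the number of $v\notin S$ with $d_S(v)\ge2$ is binomial, with mean at most $hs^2\rho^2\le\tau s^2$. It exceeds $8\tau s^2$ with probability at most $(e/8)^{8\tau s^2}\le e^{-8L^2s}$. There are at most $(h+1)^s\le e^{2Ls}$ sets $S$, and $|S|\le\tau s^2$. This gives the first part of~\eqref{eq:typical}.

The probability that some set of $j\le s^2$ vertices spans more than $5j/2$ edges is at most $\sum_{j\ge1}\bigl(h(s^4\rho)^{5/2}\bigr)^j=o(1)$. Suppose that there is no such set, and that the first part of~\eqref{eq:typical} holds. Let $T=\{v\notin S:d_S(v)\ge3\}$, and let $M$ be the number of edges between $S$ and $T$. Then $|S\cup T|\le s^2$, so $M\le\frac52(s+|T|)\le\frac52s+\frac56M$. Thus $M\le15s$. As $\sum_{v\in S}d_S(v)\le5s$, the second part follows.
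\end{proof}

A \emph{frame} consists of a set $Y\subseteq[h]$ with $|Y|\le2s^5$ and a sequence $z_1,\dots,z_r$ of $r\le s$ distinct elements of $Y$, called \emph{centres}. Its \emph{cells} in a graph $H$ on $[h]$ are the disjoint sets
\[N(z_a)\setminus\bigcup_{b<a}N(z_b),\qquad1\le a\le r.\]
Given a sequence $x_1,\dots,x_k$ in $[h]$, call a pair of indices $\{i,j\}$ \emph{unexplained} by the frame if $N(x_i)\cap N(x_j)\ne\varnothing$, neither $x_i$ nor $x_j$ lies in $Y$, and no cell contains both $x_i$ and $x_j$.

\begin{lemma}\label{lem:frame}
If $H$ is typical, then every sequence $x_1,\dots,x_k$ in $[h]$ has a frame with at most $250\tau k^2$ unexplained pairs.
\end{lemma}

\begin{proof}
Let $Y_0$ be the set of vertices that occur more than $k/s^5$ times in the sequence, so $|Y_0|\le s^5$. Let $R=\{i:x_i\notin Y_0\}$, and put $w(X)=|\{i\in R:x_i\in X\}|$ for $X\subseteq[h]$. Choose centres $z_1,\dots,z_r$ one at a time, for as long as possible, so that each new cell $C$ has $w(C)\ge\tau k$. Then $r\le1/\tau\le s$. Let $Y=Y_0\cup\{z_1,\dots,z_r\}$. Both indices of an unexplained pair lie in $R$.

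Distinct vertices $u,v$ satisfy $w(N(u)\cap N(v))\le s^2\cdot k/s^5=k/s^3$. This has two consequences. First, there are at most $r^2k/s^3\le\tau k$ indices $i\in R$ for which $x_i$ is adjacent to two centres. Second, as no further centre can be added,
\begin{equation}\label{eq:light}
w(N(v))\le\tau k+rk/s^3\le2\tau k\qquad\text{whenever $v$ is not a centre}.
\end{equation}
By the first consequence, at most $\tau k^2$ unexplained pairs have a centre as a common neighbour. Also, at most $\tau k^2$ unexplained pairs have $x_i=x_j$.

Let $Q$ be the set of ordered pairs $(i,j)\in R^2$ for which $x_i\ne x_j$ and some non-centre $v(i,j)$ is adjacent to both $x_i$ and $x_j$. It remains to show that $|Q|\le400\tau k^2$.

Choose $i_1,\dots,i_s$ uniformly and independently from $\{1,\dots,k\}$. Call an ordered pair $(a,b)$ of distinct positions \emph{tame} if $(i_a,i_b)\in Q$ and, among the other positions $c$,
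\begin{itemize}
\item none has $x_{i_c}\in\{x_{i_a},x_{i_b}\}$, and
\item at most $8\tau s$ have $i_c\in R$ and $x_{i_c}\in N(v(i_a,i_b))$.
\end{itemize}
Given $(i_a,i_b)\in Q$, the first condition fails with probability at most $2s/s^5\le1/4$. The second fails with probability at most $1/4$, by~\eqref{eq:light} and Markov's inequality. So some outcome has at least $s(s-1)|Q|/(2k^2)$ tame pairs.

For this outcome let $S=\{x_{i_c}:i_c\in R\}$. Different tame pairs give different ordered pairs of distinct vertices of $S$, and each of these has a common neighbour $v$ with $d_S(v)\le8\tau s+2$. By~\eqref{eq:typical}, the number of tame pairs is at most
\[2\cdot9\tau s^2+(8\tau s+1)\cdot20s\le198\tau s^2.\]
As $s$ is large, this gives $|Q|\le400\tau k^2$.
\end{proof}

Whether an edge is lost to~(b) depends on the other edges. The next lemma deals with this dependence.

\begin{lemma}\label{lem:blocking}
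Let $P$ be a finite set, and let $B\colon2^P\to2^P$ be increasing with respect to inclusion. Suppose that whenever $g\in B(F)$, there is $F_g\subseteq F\setminus\{g\}$ with $|F_g|\le2$ and $g\in B(F_g)$. Let $\mathbf F$ contain each element of $P$ independently with probability $\rho\le1/2$. Then, for all $b\ge0$ and $0<\theta\le1$,
\[\Pr\bigl(\mathbf F\subseteq B(\mathbf F)\text{ and }|B(\mathbf F)|\le b\bigr)\le\exp\bigl(-\rho|P|+2\rho\theta|P|+2\rho\theta^{-4}b\bigr).\]
\end{lemma}

\begin{proof}
Suppose that $F\subseteq B(F)$ and $|B(F)|\le b$. Join each $g\in F$ to the elements of $F_g$. This gives a graph on $F$ with at most $2|F|$ edges, which by Tur\'an's theorem has an independent set $F'$ of size at least $|F|/5$. With $F''=F\setminus F'$, we have $F'\subseteq B(F'')$, $|B(F'')|\le b$ and $|F''|\le4|F'|$. Put $\lambda=\rho/(1-\rho)\le2\rho$. Then $\lambda^{|F|}\le(\theta\lambda)^{|F''|}(\theta^{-4}\lambda)^{|F'|}$, so the probability in question is at most
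\[(1-\rho)^{|P|}\sum_{F'':\,|B(F'')|\le b}(\theta\lambda)^{|F''|}\sum_{F'\subseteq B(F'')}(\theta^{-4}\lambda)^{|F'|}\le(1-\rho)^{|P|}(1+\theta\lambda)^{|P|}(1+\theta^{-4}\lambda)^b.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:construction}]
Let $H_1,H_2$ be independent copies of $G(h,\rho)$. Independently of them, choose points $v_i=(x_i^1,x_i^2)$, $1\le i\le k$, uniformly and independently from $[h]^2$. Let $\mathcal E$ be the event that $H_1$ and $H_2$ are typical and $v_1,\dots,v_k$ span no edge of $H_1*H_2$. By Lemma~\ref{lem:typical} there are typical $H_1,H_2$ with $t_k(H_1*H_2)\le2\Pr(\mathcal E)$, and typicality gives the required maximum degree. So it suffices to prove that
\begin{equation}\label{eq:goal}
\Pr(\mathcal E)\le(2\rho+k^{-\gamma})^k\exp\bigl(O(k(\log L)^2/L)\bigr).
\end{equation}

Fix two frames, with sets $Y_1$ and $Y_2$. Let $\mathcal E'$ be the event that $\mathcal E$ holds and that, for each $\sigma$, the $\sigma$th frame leaves at most $250\tau k^2$ pairs unexplained for the sequence $x_1^\sigma,\dots,x_k^\sigma$ in $H_\sigma$. There are at most $(h+1)^{6s^5}=e^{O(k/L)}$ pairs of frames. By Lemma~\ref{lem:frame}, it is therefore enough to prove~\eqref{eq:goal} for $\mathcal E'$.

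Expose the edges of each $H_\sigma$ at the centres of its frame. This determines the cells. We may assume that every cell has at most $\rho'h$ vertices, since otherwise $\mathcal E'$ fails. All probabilities below are conditional on this exposure.

Next expose $v_1,\dots,v_k$. Call an index $i$ \emph{$\sigma$-fresh} if $x_i^\sigma$ lies neither in $Y_\sigma$ nor in a cell of $H_\sigma$, and differs from $x_1^\sigma,\dots,x_{i-1}^\sigma$. Call $i$ \emph{lost} if $x_i^1\in Y_1$, or $x_i^2\in Y_2$, or $i$ is neither $1$-fresh nor $2$-fresh. Let $P_\sigma$ be the set of pairs $\{i,j\}$ of $\sigma$-fresh indices, neither of them lost, such that no cell of $H_{3-\sigma}$ contains both $x_i^{3-\sigma}$ and $x_j^{3-\sigma}$. Let $P$ be the disjoint union of $P_1$ and $P_2$.

\medskip\noindent\emph{The probability for a given sample.}
Identify $\{i,j\}\in P_\sigma$ with the potential edge $x_i^\sigma x_j^\sigma$ of $H_\sigma$. By freshness, these potential edges are distinct and have not been exposed. Expose all other potential edges of $H_1$ and $H_2$, and let $\mathbf F$ be the set of members of $P$ that are edges.

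For $F\subseteq P$, let $B(F)$ be the set of members $\{i,j\}$ of $P$ for which $v_i,v_j$ violate~(b) when $\mathbf F=F$. The map $B$ is increasing. A violation is witnessed by at most two edges to a common neighbour, and neither of these is the potential edge in question. So Lemma~\ref{lem:blocking} applies to $B$.

Suppose that $\mathcal E'$ holds. Then $\mathbf F\subseteq B(\mathbf F)$, as the sample spans no edge. By the definition of $P$, every member of $B(\mathbf F)$ is unexplained in one of the two coordinates. Each pair of indices occurs at most twice in $P$, so $|B(\mathbf F)|\le1000\tau k^2$. Applying Lemma~\ref{lem:blocking} with $\theta=L^{-2}$, and using $|P|\le k^2$, we get
\begin{equation}\label{eq:conditional}
\Pr(\mathcal E'\mid v_1,\dots,v_k)\le\exp\bigl(-\rho|P|+O(k/L)\bigr).
\end{equation}

\medskip\noindent\emph{The size of $P$.}
Let $u$ be the number of indices that are both $1$-fresh and $2$-fresh, and let $\ell$ be the number of lost indices. Let $A_\sigma$ be the set of indices that are neither lost nor $\sigma$-fresh. These are $(3-\sigma)$-fresh, and $u+\ell+|A_1|+|A_2|=k$. Let $D_\sigma$ be a cell of $H_\sigma$ that contains $x_i^\sigma$ for as many $i\in A_\sigma$ as possible, with $D_\sigma=\varnothing$ if there are no cells. Let $y_\sigma$ be the number of $i\in A_\sigma$ with $x_i^\sigma\notin D_\sigma$.

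At most $\frac12|A_\sigma|(|A_\sigma|-y_\sigma)$ pairs from $A_\sigma$ have their $\sigma$th coordinates in a common cell. Hence
\[|P_{3-\sigma}|\ge\binom{u+|A_\sigma|}{2}-\tfrac12|A_\sigma|(|A_\sigma|-y_\sigma)\ge\tfrac12u^2+u|A_\sigma|+\tfrac12y_\sigma^2-\tfrac12k.\]
Summing over $\sigma$ and using $u\le k-\ell$, we obtain
\[|P|\ge u(k-\ell)+\tfrac12(y_1^2+y_2^2)-k\ge k(u-\ell)+\ell^2+\tfrac12(y_1^2+y_2^2)-k.\]
Put $K=L^{40}$, and apply the inequality $\frac12\rho y^2\ge y\log K-(\log K)^2/(2\rho)$ with $y=y_1$, $y=y_2$ and $y=\ell$. As $e^{\rho k}=k^\gamma$, this gives
\begin{equation}\label{eq:linear}
e^{-\rho|P|}\le k^{-\gamma u}\,(k^\gamma K^{-2})^\ell\,K^{-y_1-y_2}\exp\bigl(O(k(\log L)^2/L)\bigr).
\end{equation}

\medskip\noindent\emph{Averaging over the sample.}
There are at most $s^2$ possibilities for $(D_1,D_2)$. Fix one of them, independently of the sample, and define
\[\xi_i=\begin{cases}
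k^{-\gamma}&\text{if $i$ is both $1$-fresh and $2$-fresh},\\
k^\gamma K^{-2}&\text{if $i$ is lost},\\
1&\text{if $i\in A_\sigma$ and $x_i^\sigma\in D_\sigma$ for some $\sigma$},\\
K^{-1}&\text{otherwise}.
\end{cases}\]
Then $\xi_i$ is determined by $v_1,\dots,v_i$. Condition on $v_1,\dots,v_{i-1}$. The probability that $i$ is not $\sigma$-fresh is at most $(k+2s^5)/h+s\rho'\le K/(2k)$, and these two events, for $\sigma=1$ and $\sigma=2$, are independent. So $i$ is lost with probability at most $4s^5/h+K^2/(4k^2)\le K^2/k^2$. The third case has probability at most $2\rho'$, and the fourth at most $K/k$. Therefore
\[\E[\xi_i\mid v_1,\dots,v_{i-1}]\le k^{-\gamma}+k^{\gamma-2}+2\rho'+k^{-1}\le(2\rho+k^{-\gamma})\bigl(1+O(1/L)\bigr),\]
and so $\E[\xi_1\cdots\xi_k]\le(2\rho+k^{-\gamma})^ke^{O(k/L)}$.

For every sample, the product $k^{-\gamma u}(k^\gamma K^{-2})^\ell K^{-y_1-y_2}$ equals $\xi_1\cdots\xi_k$ for one of the choices of $(D_1,D_2)$. Its expectation is thus at most $s^2(2\rho+k^{-\gamma})^ke^{O(k/L)}$. Together with~\eqref{eq:conditional} and~\eqref{eq:linear}, this proves~\eqref{eq:goal} for $\mathcal E'$.
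\end{proof}

\begin{remark}
For fixed $\gamma<1$, Propositions~\ref{prop:exact} and~\ref{prop:construction} show that the infimum of $t_k(G)^{1/k}$ over triangle-free graphs with $d(G)\le2\rho'|V(G)|$ is $(1+o(1))k^{-\gamma}$. So at each of these densities the bound $(1-p)^{\binom k2}$ is sharp up to a factor $e^{o(k)}$.
\end{remark}

\section{Conclusion}\label{sec:conclusion}

\noindent
We have determined $f(n,k)$ up to a factor $e^{o(k)}$ for all $n\ge k^3$. The second-order term remains open: by Remark~\ref{rem:allk} and Proposition~\ref{prop:construction}, the quantity $kc_k^{1/k}-2\log k$ lies between $-2\log\log k-O(1)$ and $O((\log\log k)^2)$.

The exponent $3$ marks the limit of the induction. Theorem~\ref{thm:count} counts independent sets only up to about the size $(n/d)\log d$ guaranteed by Shearer's theorem, and at density $2(\log k)/k$ this size reaches $k$ when $n=k^{3+o(1)}$. For $n=k^\beta$ with $2\le\beta<3$, the argument of Section~\ref{sec:proof} gives the constant $\beta-1$ in place of $2$, whereas the upper bound holds for every $n$. We expect the upper bound to be correct.

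\begin{conjecture}
As $k\to\infty$, we have $f(n,k)=\bigl((2+o(1))\frac{\log k}{k}\bigr)^k\binom nk$ uniformly for $n\ge k^2$.
\end{conjecture}

Erd\H{o}s's question for larger forbidden cliques is tied to other off-diagonal Ramsey numbers. By the sampling argument of Lemma~\ref{lem:sampling}, a $K_r$-free graph $G$ with $t_k(G)^{1/k}=O\bigl((\log k/k)^{r-2}\bigr)$ would give $R(r,k)=\Omega\bigl(k^{r-1}/(\log k)^{r-2}\bigr)$, matching the upper bound in~\cite{AKS80}.

\begin{thebibliography}{99}

\bibitem{AKS80}
M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi.
A note on Ramsey numbers.
\emph{J. Combin. Theory Ser. A}, 29:354--360, 1980.

\bibitem{AR05}
N.~Alon and V.~R\"odl.
Sharp bounds for some multicolor Ramsey numbers.
\emph{Combinatorica}, 25:125--141, 2005.

\bibitem{BHK25}
P.~Buys, J.~van den Heuvel, and R.~J. Kang.
Triangle-free graphs with the fewest independent sets.
arXiv:2503.10002, 2025.

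\bibitem{CJMS25}
M.~Campos, M.~Jenssen, M.~Michelen, and J.~Sahasrabudhe.
A new lower bound for the Ramsey numbers $R(3,k)$.
arXiv:2505.13371, 2025.

\bibitem{CDM14}
J.~Cooper, K.~Dutta, and D.~Mubayi.
Counting independent sets in hypergraphs.
\emph{Combin. Probab. Comput.}, 23:539--550, 2014.

\bibitem{CM14}
J.~Cooper and D.~Mubayi.
Counting independent sets in triangle-free graphs.
\emph{Proc. Amer. Math. Soc.}, 142:3325--3334, 2014.

\bibitem{DHMNS13}
S.~Das, H.~Huang, J.~Ma, H.~Naves, and B.~Sudakov.
A problem of Erd\H{o}s on the minimum number of $k$-cliques.
\emph{J. Combin. Theory Ser. B}, 103:344--373, 2013.

\bibitem{DJPR18}
E.~Davies, M.~Jenssen, W.~Perkins, and B.~Roberts.
On the average size of independent sets in triangle-free graphs.
\emph{Proc. Amer. Math. Soc.}, 146:111--124, 2018.

\bibitem{Erd62}
P.~Erd\H{o}s.
On the number of complete subgraphs contained in certain graphs.
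\emph{Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl.}, 7:459--464, 1962.

\bibitem{Goo59}
A.~W. Goodman.
On sets of acquaintances and strangers at any party.
\emph{Amer. Math. Monthly}, 66:778--783, 1959.

\bibitem{GNNW24}
P.~Gupta, N.~Ndiaye, S.~Norin, and L.~Wei.
Optimizing the CGMS upper bound on Ramsey numbers.
arXiv:2407.19026, 2024.

\bibitem{HHHKP26}
S.~Harris, Z.~Hefty, P.~Horn, D.~King, and F.~Pfender.
A short proof that $R(3,k)=\Theta(k^2/\log k)$.
arXiv:2609.01782, 2026.

\bibitem{HHKP25}
Z.~Hefty, P.~Horn, D.~King, and F.~Pfender.
Improving $R(3,k)$ in just two bites.
arXiv:2510.19718, 2025.

\bibitem{Kim95}
J.~H. Kim.
The Ramsey number $R(3,t)$ has order of magnitude $t^2/\log t$.
\emph{Random Structures Algorithms}, 7:173--207, 1995.

\bibitem{Nik01}
V.~Nikiforov.
On the minimum number of $k$-cliques in graphs with restricted independence number.
\emph{Combin. Probab. Comput.}, 10:361--366, 2001.

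\bibitem{PPSS22}
O.~Parczyk, S.~Pokutta, C.~Spiegel, and T.~Szab\'o.
New Ramsey multiplicity bounds and search heuristics.
arXiv:2206.04036, 2022.

\bibitem{PV13}
O.~Pikhurko and E.~R. Vaughan.
Minimum number of $k$-cliques in graphs with bounded independence number.
\emph{Combin. Probab. Comput.}, 22:910--934, 2013.

\bibitem{She83}
J.~B. Shearer.
A note on the independence number of triangle-free graphs.
\emph{Discrete Math.}, 46:83--87, 1983.

\end{thebibliography}

\end{document}
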